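\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\d{\partial}
\def\a{\alpha}
\def\g{\gamma}
\def\s{\sigma}
\def\e{\epsilon}
\def\G{\Gamma}
\def\tM{\widetilde M}
\def\tor{\rho^{(2)}}
\def\vol{\operatorname{vol}}

\title{$L^2$-Torsion of Aspherical Manifolds in Terms of Amenable Strata \& Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that amenable localization and Poincar\'e duality control the $L^2$-torsion of a closed aspherical $n$-manifold $M$ with a sofic fundamental group. If $M$ is $L^2$-acyclic and is divided into amenable strata, then its $L^2$-torsion is bounded by a weighted count of the $0$-dimensional strata. It is also bounded in terms of the volume entropy and the volume. As a result, the $L^2$-torsion vanishes if $M$ has an amenable open cover of multiplicity at most $n$, or if its minimal volume is zero. For sofic groups, this proves the vanishing predicted by L\"uck's conjecture on simplicial volume under both of Gromov's classical criteria. The main tool is an estimate for the $L^2$-torsion of a homotopy retract that does not involve the norms of the retraction.
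\end{abstract}

\section{Introduction}

The starting point of this article is the work of Katz \cite{K}, which, together with \cite{AK}, develops an idea of Gromov \cite{Gr2}. When the strata of a manifold have amenable fundamental groups, its homology classes can be localized to the deep strata. Poincar\'e duality then turns the number of these strata into a bound for other invariants. In \cite{K}, the invariants are simplicial semi-norms and ranks of normed homology spaces. We apply the same principle to a spectral invariant, the \emph{$L^2$-torsion} $\tor(\tM)$ of the universal cover of a closed aspherical manifold $M$ (see Section 2 for the definition).

Dimension three shows what to expect. If $M$ is a closed oriented aspherical $3$-manifold, then $-6\pi\,\tor(\tM)$ is the total volume of its hyperbolic pieces \cite{LS}. So the $L^2$-torsion is a fixed multiple of the simplicial volume $\|M\|$. In even dimensions, the $L^2$-torsion of an $L^2$-acyclic manifold vanishes by duality. In odd dimensions $n\geq 5$, there is no general formula. L\"uck conjectured that, for a closed oriented aspherical $M$, the equality $\|M\|=0$ forces the vanishing of all $L^2$-Betti numbers and of $\tor(\tM)$ (\cite{L2}, Conjecture 14.1).

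Gromov \cite{Gr1} found two basic reasons for $\|M\|$ to vanish or to be small. His Vanishing Theorem says that $\|M\|=0$ if $M$ has an amenable open cover of multiplicity at most $n$. His Main Inequality bounds $\|M\|$ by the volume under a lower Ricci bound, by way of the volume entropy. Sauer proved counterparts of the Vanishing Theorem and of the volume bound for the $L^2$-Betti numbers \cite{S1}, and later for the growth of torsion in the homology of finite covers \cite{S2}. The first of these was strengthened in \cite{LMS} to the vanishing of the integral foliated simplicial volume.

To our knowledge, both counterparts have remained open for the $L^2$-torsion itself. The closest vanishing results concern groups with an infinite elementary amenable normal subgroup \cite{W} and amenable groups \cite{LT}. \smallskip

We settle both problems for \emph{sofic} fundamental groups. This class contains all residually finite and all amenable groups, and it is the standard setting in which the $L^2$-torsion is known to be defined and homotopy invariant \cite{ES}. Let $M$ be a closed aspherical triangulated $n$-manifold whose fundamental group is sofic, and put
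$$c_n=2^{n+2}\log(n+2).$$

\begin{itemize}
\item If $M$ is $L^2$-acyclic and is divided into amenable strata, then
$$|\tor(\tM)|\leq c_n\sum_p\theta(p).$$
Here $p$ runs over the $0$-dimensional strata, and $\theta(p)$ depends only on the local picture at $p$ (Theorem \ref{th:loc} and Corollary \ref{cor:strata}). \smallskip

\item If $M$ has an amenable open cover of multiplicity at most $n$, then $\tor(\tM)=0$ (Corollary \ref{cor:cover}). \smallskip

\item If $M$ is $L^2$-acyclic and Riemannian, with volume entropy $\operatorname{ent}(M)$, then
$$|\tor(\tM)|\leq const(n)\cdot\operatorname{ent}(M)^n\vol(M)$$
(Theorem \ref{th:ent}). Hence the minimal volume bounds the $L^2$-torsion, and the $L^2$-torsion vanishes when the minimal volume is small enough (Corollary \ref{cor:vol}).
\end{itemize}

All our proofs use soficity. We make no claim about L\"uck's conjecture under the sole hypothesis $\|M\|=0$. \smallskip

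Let us explain what has to be overcome. Localization and duality exhibit the chain complex of $\tM$ as a homotopy retract of a small complex. Betti numbers and orders of torsion subgroups can only drop under a retraction, and this is how they are estimated in \cite{Sch}, \cite{S2}, \cite{FLPS}. The $L^2$-torsion is an alternating sum of logarithms of determinants, and it has no such monotonicity. The norms of the retraction depend on F\o lner sets and may be arbitrarily large. Nor can we simply pass to the limit from finite covers, since determinant approximation fails in general \cite{Ka}.

We split the $L^2$-torsion into three kinds of terms. They come from torsion homology, from regulators, and from singular values that escape to zero in the finite approximations. Each term is bounded by the size of the small complex. The norms of the retraction enter only through subspaces of negligible dimension, so they disappear in the limit. \smallskip

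The paper is organized as follows. In Section 2, we recall the $L^2$-torsion and sofic actions, and we describe finite models of measurable families of chain complexes. Section 3 is algebraic. Its main result, Theorem \ref{th:dom}, bounds the $L^2$-torsion of a dominated complex. In Section 4, we produce the dominating complexes by localizing Poincar\'e duality, and we derive the results listed above. We also prove determinant approximation for manifolds with amenable covers of small multiplicity (Theorem \ref{th:approx}).

\section{Basics of $L^2$-Torsion and Sofic Actions}

All chain complexes that we call finite have finitely many nonzero terms, in nonnegative degrees.

Let $\G$ be a countable group and $C$ a finite complex of based, finitely generated free $\Z\G$-modules. Denote by $\nu_k$ the spectral measure of $(\d_k^\ast\d_k)^{1/2}$ on the $\ell^2$-completion of $C_k$, taken with respect to the von Neumann trace. The Fuglede--Kadison determinant is given by
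$$\log\det\d_k=\int_{(0,\infty)}\log s\;d\nu_k(s).$$
We say that $C$ is \emph{$L^2$-acyclic} if all its $L^2$-Betti numbers $b_k^{(2)}$ vanish. If, in addition, the integrals above are finite, then
$$\tor(C)=\sum_k(-1)^k\log\det\d_{k+1}.$$
For a closed triangulated manifold $M$, we put $\tor(\tM)=\tor(C_\ast(\tM))$. This number does not depend on the triangulation and is multiplicative under finite covers \cite{L2}. \smallskip

We need the classical analogue of this definition. Let $C$ be a finite complex of based, finitely generated free abelian groups, with the bases declared orthonormal. For a lattice $L$ in a Euclidean space, let $\operatorname{cov}(L)$ be its covolume in its own span. We put $\operatorname{cov}(0)=1$. Any lattice of integer vectors has covolume at least $1$.

Let $Z_k$ and $B_k$ be the integral cycles and boundaries, and $T_k$ the torsion subgroup of $H_k(C)$. The \emph{regulator} $R_k$ is the covolume of the image of $Z_k$ in the Euclidean quotient $(C_k\otimes\R)/(B_k\otimes\R)$. Finally, $\det'$ stands for the product of the nonzero singular values of a matrix. The next lemma is well known (see \cite{BV}, Section 2).

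\begin{lemma}\label{lem:classical}
We have $1\leq|T_k|\leq\operatorname{cov}(B_k)\leq\det'\d_{k+1}$ and
\begin{equation}\label{eq:classical}
\sum_k(-1)^k\log{\det}'\,\d_{k+1}=\sum_k(-1)^k\big(\log|T_k|-\log R_k\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $Z_{k+1}$ is a direct summand of $C_{k+1}$, the orthogonal projection of $C_{k+1}$ to $Z_{k+1}^\perp$ has covolume $1/\operatorname{cov}(Z_{k+1})$. Hence
$${\det}'\,\d_{k+1}=\operatorname{cov}(B_k)\operatorname{cov}(Z_{k+1}).$$
Put $\bar B_k=C_k\cap(B_k\otimes\R)$. Then $\operatorname{cov}(B_k)=|T_k|\operatorname{cov}(\bar B_k)$ and $\operatorname{cov}(Z_k)=R_k\operatorname{cov}(\bar B_k)$. The inequalities follow. Moreover,
$${\det}'\,\d_{k+1}=|T_k|\,R_k^{-1}\operatorname{cov}(Z_k)\operatorname{cov}(Z_{k+1}).$$
The last two factors cancel in the alternating product, because $\operatorname{cov}(Z_0)=1$.
\end{proof}

From now on, an \emph{action} $\a$ is an essentially free, measure-preserving action of $\G$ on a standard probability space $(X,\mu)$. We ignore null sets. Limits in $i$, and the symbol $o(\cdot)$, refer to a fixed nonprincipal ultrafilter on the natural numbers. \smallskip

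\noindent{\bf Definition 2.1.} A \emph{sofic approximation} of $\a$ consists of finite sets $\Omega_i$ of cardinalities $N_i$, permutations $\g_i$ of $\Omega_i$ for each $\g\in\G$, and subsets $A_i\subset\Omega_i$ for each measurable $A\subset X$. We require that $|A_i|/N_i\to\mu(A)$, and that each instance of the following rules holds outside a set of $o(N_i)$ points:
\begin{itemize}
\item $(\g\g')_i=\g_i\g'_i$, and $\g_i$ has no fixed points if $\g\neq1$;
\item $A\mapsto A_i$ respects the Boolean operations, and $(\g A)_i=\g_iA_i$.
\end{itemize}
An action that has a sofic approximation is called \emph{sofic} (see \cite{EL}, \cite{P}). \hfill$\diamondsuit$
\smallskip

The Bernoulli actions of an infinite sofic group are sofic \cite{EL}, \cite{P}. To see this, label the points of a sofic approximation of the group by independent samples from the base space. A second moment estimate shows that the cylinder sets occur with the right frequencies. The assignment $A\mapsto A_i$ then extends to all measurable sets, since the measure algebra of the ultraproduct is complete.

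In the same way, let $\G_1\supset\G_2\supset\cdots$ be normal subgroups of finite index with trivial intersection. Then the sets $\G/\G_i$ form a sofic approximation of the action on $\varprojlim\G/\G_i$, for any choice of the ultrafilter. \smallskip

\noindent{\bf Definition 2.2.} Let $Y$ be a free $\G$-set with finitely many orbits, represented by $y_1,\dots,y_p$. A \emph{family} is an invariant measurable set $E\subset X\times Y$. We view it as the collection of free abelian groups $\Z[E_x]$, where $E_x=\{y:(x,y)\in E\}$. Its \emph{size} is
$$|E|=\sum_j\mu(E^j),\qquad\text{where } E^j=\{x:(x,y_j)\in E\}.$$

A \emph{local map} $A:E\to E'$ is a measurable collection of homomorphisms $A_x:\Z[E_x]\to\Z[E'_x]$ with $A_{\g x}\g=\g A_x$, such that for each $y$ the chain $A_x(y)$ takes finitely many values as $x$ varies. Let $\|A\|_1$ be the maximum of the $\ell^1$-norms of these chains. \hfill$\diamondsuit$
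\smallskip

A based, finitely generated free $\Z\G$-module $\Z[Y]$ is the same thing as the constant family $X\times Y$. Homomorphisms between such modules are local maps.

Consider sequences of integer matrices with $O(N_i)$ rows and columns. We call such a sequence \emph{tame} if the $\ell^1$-norms of the rows and columns are bounded independently of $i$. The operator norms are then bounded too. A tame sequence is \emph{negligible} if it has $o(N_i)$ nonzero entries. The product of a tame and a negligible sequence, in either order, is negligible.

\begin{lemma}\label{lem:models}
A sofic approximation assigns to each family $E$ based free abelian groups $E_i$ of ranks $|E|N_i+o(N_i)$, and to each local map $A$ a tame sequence $A_i$, so that:
\begin{itemize}
\item identities, sums and compositions are preserved up to negligible sequences;
\item all but $o(N_i)$ columns of $A_i$ have $\ell^1$-norm at most $\|A\|_1$;
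\item if $A$ is a matrix over $\Z\G$, then the counting measure of the eigenvalues of $(A_i^TA_i)^{1/2}$, divided by $N_i$, converges weakly to the spectral measure of $(A^\ast A)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The basis of $E_i$ consists of the pairs $(\omega,j)$ with $\omega\in(E^j)_i$. Write
$$A_x(y_j)=\sum_{l,\g}a_{jl\g}(x)\,\g y'_l.$$
This is a finite sum whose coefficients are integer-valued simple functions. Transfer each coefficient to a function $a_{jl\g,i}$ on $\Omega_i$ by transferring its level sets. Put
$$A_i(\omega,j)=\sum_{l,\g}a_{jl\g,i}(\omega)\,(\g_i^{-1}\omega,l),$$
omitting the terms that are not in the basis of $E'_i$. This sequence is tame because the $\g_i$ are permutations.

Each assertion in the first two bullets involves finitely many instances of the rules in Definition 2.1, so it fails on at most $o(N_i)$ columns. For a matrix over $\Z\G$, the same rules show that $A_i^T-(A^\ast)_i$ is negligible. They also show that $N_i^{-1}\operatorname{tr}(A_i^TA_i)^m$ converges to the von Neumann trace of $(A^\ast A)^m$ for every $m$. The supports of the measures are uniformly bounded, so convergence of moments gives the last bullet.
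\end{proof}

\section{Dominated Complexes and their Torsion}

We begin with complexes of abelian groups. For an integer matrix $A$ with singular values $s_j$, put $p(A)=\sum_j\log^+s_j$. Since $1\leq\det'A\leq e^{p(A)}$, we have
\begin{equation}\label{eq:small}
\sum_{s_j>0}\log^+(1/s_j)\leq p(A).
\end{equation}
Hadamard's inequality, applied to $1+A^TA$, gives
\begin{equation}\label{eq:hadamard}
p(A)\leq\tfrac12\log\det(1+A^TA)\leq\sum_e\log\big(1+\|Ae\|_{\ell^1}\big),
\end{equation}
where $e$ runs over the basis of the source.

The next lemma locates the places where the norms of a retraction matter. Its first part is familiar from the study of torsion growth \cite{S2}. Its last part uses the argument by which Gromov and Shubin \cite{GS} compare spectra near zero.

\begin{lemma}\label{lem:retract}
Let $C$ and $D$ be finite complexes of based, finitely generated free abelian groups. Let $f:C\to D$ and $g:D\to C$ be chain maps with $1-gf=\d h+h\d$. Assume that the operator norms of $f$, $g$, $h$ are at most $K$, where $K\geq1$. Put $p_k=p(\d_k^D)$, and let $b_k$ be the rank of $H_k(C)$. Then:
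\begin{enumerate}
\item $b_k\leq\operatorname{rk}D_k$ and $\log|T_k(C)|\leq p_{k+1}$;
\item $-p_{k+1}-b_k\log K\leq\log R_k(C)\leq p_k+b_k\log K$;
\item if $s_1\leq\dots\leq s_m$ are the $m$ smallest nonzero singular values of $\d_k^C$, and $s_m\leq1/(2K)$, then
$$\sum_{j\leq m}\log(1/s_j)\leq p_k+m\log(2K^2).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $f$ embeds $H_k(C)$ in $H_k(D)$. Now apply Lemma \ref{lem:classical} to $D$. \smallskip

(2) Choose integral cycles $z_1,\dots,z_{b_k}$ that form a basis of $H_k(C)/T_k(C)$. Their images $fz_j$ are linearly independent in the Euclidean quotient $(D_k\otimes\R)/(B_k(D)\otimes\R)$. Let $V$ be the volume of the parallelepiped that they span there. The map induced by $f$ on the Euclidean quotients has norm at most $K$, so $V\leq K^{b_k}R_k(C)$.

The lattice generated by $B_k(D)$ and the $fz_j$ consists of integer vectors, and its covolume is $V\operatorname{cov}(B_k(D))$. Therefore
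$$1\leq V\operatorname{cov}(B_k(D))\leq K^{b_k}R_k(C)\,e^{p_{k+1}}.$$
This is the left inequality.

For the right one, use the same argument for the transposed complexes, with $g^T$ in the role of $f$. In the space of harmonic chains, the integral cohomology lattice is dual to the integral homology lattice, so its covolume is $1/R_k(C)$. The differential that enters degree $k$ is now the transpose of $\d_k^D$. \smallskip

(3) Let $\pi$ and $\pi'$ be the orthogonal projections onto $(\ker\d_k^C)^\perp$ and $(\ker\d_k^D)^\perp$. Fix $j\leq m$. There is a $j$-dimensional subspace $L\subset(\ker\d_k^C)^\perp$ on which $|\d u|\leq s_j|u|$. Since $g$ takes cycles to cycles, each $u\in L$ satisfies
$$u=\pi g\pi'fu+\pi h\d u.$$
Thus $|u|\leq K|\pi'fu|+|u|/2$, that is, $|u|\leq2K|\pi'fu|$. So $\pi'f$ is injective on $L$, and
$$|\d\pi'fu|=|f\d u|\leq2K^2s_j\,|\pi'fu|.$$
By the minimax principle, the $j$-th smallest nonzero singular value of $\d_k^D$ is at most $2K^2s_j$. Take logarithms, sum over $j$, and use (\ref{eq:small}).
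\end{proof}

Now fix a sofic approximation of an action of $\G$, and a finite complex $C$ of based, finitely generated free $\Z\G$-modules. In the models from Lemma \ref{lem:models}, the equation $\d\d=0$ may fail on $o(N_i)$ basis vectors.

We repair this by induction on the degree. Discard a basis vector $e$ if $\d\d e\neq0$, or if $\d e$ involves a vector that has already been discarded. The rows of $\d$ have bounded $\ell^1$-norms, so only $o(N_i)$ vectors are lost. The remaining ones span a genuine complex, which we denote by $C^i$. The limits of the spectral measures are unaffected.

With $s$ running over the singular values of $\d_k$ in $C^i$, we introduce
$$\tau_k=\lim_i\frac{\log|T_k(C^i)|}{N_i},\qquad r_k=\lim_i\frac{\log R_k(C^i)}{N_i},\qquad \delta_k=\lim_{\lambda\to0}\,\lim_i\frac1{N_i}\sum_{0<s\leq\lambda}\log\frac1s.$$
These numbers are finite, by (\ref{eq:small}), (\ref{eq:hadamard}), and Lemma \ref{lem:retract} with $D=C^i$. We call $\delta_k$ the \emph{defect}. The proof of the next lemma follows L\"uck's approximation argument \cite{L1}.

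\begin{lemma}\label{lem:three}
Let $F_k^i(\lambda)$ be the number of singular values of $\d_k$ in $C^i$ that lie in $(0,\lambda]$. Then
\begin{equation}\label{eq:luck}
\lim_{\lambda\to0}\,\lim_i\frac{F_k^i(\lambda)}{N_i}=0,\qquad\lim_i\frac{b_k(C^i)}{N_i}=b_k^{(2)}(C),
\end{equation}
\begin{equation}\label{eq:defect}
\log\det\d_k=\lim_i\frac{\log{\det}'(\d_k\,|\,C^i)}{N_i}+\delta_k.
\end{equation}
In particular, if $C$ is $L^2$-acyclic, then $\tor(C)$ is defined, and
\begin{equation}\label{eq:three}
\tor(C)=\sum_k(-1)^k\big(\tau_k-r_k+\delta_{k+1}\big).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{eq:small}) and (\ref{eq:hadamard}), we have $F_k^i(\lambda)\log(1/\lambda)\leq const\cdot N_i$ for $\lambda<1$, with a constant independent of $\lambda$ and $i$. This proves the first equality in (\ref{eq:luck}). Together with the weak convergence from Lemma \ref{lem:models}, it shows that the normalized dimensions of the kernels of $\d_k$ converge to $\nu_k(\{0\})$. The second equality follows.

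If $\lambda>0$ is not an atom of $\nu_k$, then
$$\lim_i\frac1{N_i}\sum_{s>\lambda}\log s=\int_{(\lambda,\infty)}\log s\;d\nu_k(s).$$
Letting $\lambda\to0$ gives (\ref{eq:defect}). Formula (\ref{eq:three}) results from (\ref{eq:defect}) and (\ref{eq:classical}).
\end{proof}

\noindent{\bf Definition 3.1.} Let $D$ be a finite chain complex of families whose differentials are local maps. We say that $D$ \emph{dominates} $C$ if there are local chain maps $f:C\to D$ and $g:D\to C$, and a local map $h$, such that $1-gf=\d h+h\d$. \hfill$\diamondsuit$
\smallskip

In the finite models, these equations hold only up to negligible errors. Torsion subgroups and regulators require exact equations. We obtain them by attaching a few cells to the model of $D$.

\begin{lemma}\label{lem:exact}
Assume that $D$ dominates $C$ and that $\|\d_k^D\|_1\leq m$ for all $k$. Then there are complexes $D^i$ of based free abelian groups, chain maps $f^i:C^i\to D^i$ and $g^i:D^i\to C^i$, and maps $h^i$, all forming tame sequences, such that $1-g^if^i=\d h^i+h^i\d$ and
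$$\operatorname{rk}D_k^i=|D_k|N_i+o(N_i),\qquad p(\d_k\,|\,D^i)\leq|D_k|\log(m+1)\,N_i+o(N_i).$$
\end{lemma}

\begin{proof}
Take the models of $D$, $f$, $g$, $h$ from Lemma \ref{lem:models}, and drop the index $i$ from the maps. Whenever we discard $o(N_i)$ basis vectors, we delete the corresponding rows and columns. All the equations then remain true up to negligible errors.

By induction on the degree, discard a basis vector $e$ of the model of $D$ if $\d\d e\neq0$, or $\d ge\neq g\d e$, or $\d e$ involves a discarded vector. We lose $o(N_i)$ vectors. We are left with a genuine complex $D'$ and a genuine chain map $g:D'\to C^i$.

Next, call a basis vector $e$ of $C^i$ \emph{good} if
$$\d fe=f\d e,\qquad e-gfe=\d he+h\d e,$$
and $\d e$ involves only good vectors. The good vectors span a subcomplex $C'$. The other vectors span a graded group $C''$ of rank $o(N_i)$. For $e\in C''$, write $\d e=\d'e+\d''e$ with $\d'e\in C'$ and $\d''e\in C''$. The equation $\d\d=0$ gives
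\begin{equation}\label{eq:split}
\d\d'e=-\d'\d''e,\qquad\d''\d''e=0.
\end{equation}

Put $D^i=D'\oplus C''$. Its differential is the old one on $D'$, and sends $e\in C''$ to $f\d'e+\d''e$. It squares to zero by (\ref{eq:split}). Let $f^i=f$ and $h^i=h$ on $C'$, and let $g^i=g$ on $D'$. For $e\in C''$, put
$$f^ie=e,\qquad h^ie=0,\qquad g^ie=e-h\d'e.$$
Then $f^i$ is a chain map, and $1-g^if^i=\d h^i+h^i\d$ holds on both $C'$ and $C''$.

It remains to check that $g^i$ is a chain map on $C''$. Apply the homotopy equation to $\d'e\in C'$ and use (\ref{eq:split}). This gives $gf\d'e=\d'e-\d h\d'e+h\d'\d''e$. Hence
$$g^i(f\d'e+\d''e)=gf\d'e+\d''e-h\d'\d''e=\d e-\d h\d'e=\d g^ie.$$

All the sequences are tame. All but $o(N_i)$ columns of the new differential have $\ell^1$-norm at most $m$, and the remaining ones have bounded norm. So the estimate for $p$ follows from (\ref{eq:hadamard}).
\end{proof}

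\begin{theorem}[{\bf Torsion of a Dominated Complex}]\label{th:dom}
Fix a sofic action of $\G$. Let $C$ be a finite complex of based, finitely generated free $\Z\G$-modules. Assume that $C$ is dominated by a complex of families $D$ with $\|\d_k^D\|_1\leq m$ for all $k$. Put $P_k=|D_k|\log(m+1)$. Then $b_k^{(2)}(C)\leq|D_k|$. If $C$ is $L^2$-acyclic, then
\begin{equation}\label{eq:terms}
0\leq\tau_k\leq P_{k+1},\qquad-P_{k+1}\leq r_k\leq P_k,\qquad0\leq\delta_k\leq P_k,
\end{equation}
\begin{equation}\label{eq:dom}
-4\sum_{k\ \mathrm{even}}P_k\;\leq\;\tor(C)\;\leq\;4\sum_{k\ \mathrm{odd}}P_k.
\end{equation}
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:retract} to the complexes from Lemma \ref{lem:exact}. By tameness, one constant $K$ serves for all $i$. Divide by $N_i$ and pass to the limit.

Part (1) of Lemma \ref{lem:retract} and (\ref{eq:luck}) give the bounds for $b_k^{(2)}$ and $\tau_k$. In part (2), the term $b_k(C^i)\log K$ is $o(N_i)$, because $C$ is $L^2$-acyclic. This gives the bounds for $r_k$. For $\lambda\leq1/(2K)$, part (3) yields
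$$\lim_i\frac1{N_i}\sum_{0<s\leq\lambda}\log\frac1s\;\leq\;P_k+\log(2K^2)\,\lim_i\frac{F_k^i(\lambda)}{N_i}.$$
By (\ref{eq:luck}), the last term tends to zero with $\lambda$. This proves (\ref{eq:terms}).

It follows that
$$-P_k\leq\tau_k-r_k+\delta_{k+1}\leq3P_{k+1}.$$
Substituting these inequalities in (\ref{eq:three}), we get (\ref{eq:dom}).
\end{proof}

\noindent{\bf Remark 3.1.} The constant $K$ is absent from the conclusion. So we are free to use dominations in which $D$ becomes small while $f$, $g$, $h$ grow at an arbitrary rate. This is what allows general amenable groups to be used below. \hfill$\diamondsuit$

\section{Localization of the $L^2$-Torsion}

Let $M$ be a closed connected aspherical triangulated manifold of dimension $n\geq1$, and let $\G=\pi_1(M)$. We assume that $M$ is oriented. Theorems \ref{th:loc} and \ref{th:ent} and their corollaries extend to non-orientable manifolds by passing to the double cover.

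Let $S_k$ be the free abelian group on the ordered $(k+1)$-tuples of points of $\tM$, with the usual boundary operator. Then $S_\ast$ is a free $\Z\G$-resolution of $\Z$. So is $C_\ast=C_\ast(\tM)$, because $\tM$ is contractible. \smallskip

\noindent{\bf Definition 4.1.} Fix an action $\a$ of $\G$ on $(X,\mu)$. A \emph{random $k$-chain} is a bounded measurable function
$$z:X\times\tM^{k+1}\to\Z,\qquad(x,\s)\mapsto z_x(\s),$$
which is $\G$-invariant and vanishes unless $\s$ lies in a given finite set of $\G$-orbits. Measurability refers to the variable $x$. Its norm is
$$\|z\|=\sum_\s\int_X|z_x(\s)|\,d\mu(x),$$
where $\s$ runs over representatives of the orbits.

Random chains form a chain complex. Take an integral singular fundamental cycle of $M$, lift it to $\tM$, and replace each simplex by the tuple of its vertices. The result is a random cycle $z_0$ that does not depend on $x$. A random cycle homologous to $z_0$ is called \emph{fundamental}. Let $\|M\|^\a$ be the infimum of the norms of the fundamental random cycles. \hfill$\diamondsuit$
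\smallskip

Replacing singular simplices by their vertices shows that $\|M\|^\a$ does not exceed the $\a$-parametrized simplicial volume of Gromov and Schmidt \cite{Sch}, \cite{FLPS}. In particular, it does not exceed the integral simplicial volume.

The bound for the $L^2$-Betti numbers in the next theorem, and the use of the cap product to obtain it, are due to Gromov and Schmidt \cite{Sch}. The bound for the $L^2$-torsion is the new part.

\begin{theorem}[{\bf Localized Poincar\'e Duality}]\label{th:PD}
Let $\a$ be a sofic action of $\G$. Then $b_k^{(2)}(\tM)\leq\binom{n+1}{k+1}\|M\|^\a$ for all $k$. If $M$ is $L^2$-acyclic, then
$$|\tor(\tM)|\leq c_n\|M\|^\a.$$
In particular, if $\|M\|^\a=0$, then $M$ is $L^2$-acyclic and $\tor(\tM)=0$.
\end{theorem}

\begin{proof}
Let $z=z_0+\d w$ be a fundamental random cycle. Let $D_k$ be the family of pairs $(x,\s')$ such that $\s'$ is a $k$-face of a tuple $\s$ with $z_x(\s)\neq0$. These families form a chain complex with $\|\d^D_k\|_1\leq n+1$. Since the coefficients of $z$ are integers, the support of $z$ has size at most $\|z\|$. Each of the $\binom{n+1}{k+1}$ face maps is equivariant and does not increase sizes. Therefore
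\begin{equation}\label{eq:size}
|D_k|\leq\binom{n+1}{k+1}\|z\|.
\end{equation}
We claim that $D$ dominates $C_\ast$.

Choose a $\Z\G$-chain map $g:S_\ast\to C_\ast$ that preserves the augmentations. Its restriction to $D$ is a local chain map. Let $C_c^\ast$ be the complex of finitely supported simplicial cochains on $\tM$. For $\psi\in C_c^p$ and a random $q$-chain $u$, put
$$\Theta_u(\psi)_x=\sum_{(v_0,\dots,v_q)}u_x(v_0,\dots,v_q)\;\psi\big(g(v_0,\dots,v_p)\big)\;(v_p,\dots,v_q).$$
This is the cap product of $g^\ast\psi$ with $u_x$. Only finitely many tuples can contribute, and they can be listed independently of $x$, because $u$ lives on finitely many orbits and $\psi$ has finite support. Hence $g\Theta_u$ is a local map. The usual boundary formula reads
$$\d\,\Theta_u(\psi)=(-1)^p\big(\Theta_{\d u}(\psi)-\Theta_u(\delta\psi)\big).$$

Place $C_c^p$ in degree $n-p$ and give it the differential $(-1)^{p+1}\delta$. Then $\Theta_z$ is a local chain map $C_c^{n-\ast}\to D$. Moreover, the maps $(-1)^pg\Theta_w$ form a local chain homotopy between $g\Theta_z$ and $g\Theta_{z_0}$.

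The map $g\Theta_{z_0}:C_c^{n-\ast}\to C_\ast$ is the cap product with $[M]$, computed from a diagonal approximation of a free resolution. By Poincar\'e duality for $\tM$, it is an isomorphism in homology. Both complexes are finite and free over $\Z\G$, so it has a $\Z\G$-linear homotopy inverse $Q$. Put $f=\Theta_zQ$. Then $gf$ is homotopic to $g\Theta_{z_0}Q$, and hence to the identity, through local maps. This proves the claim.

Now apply Theorem \ref{th:dom} with $m=n+1$. The sum of $\binom{n+1}{k+1}$ over the $k\geq0$ of either parity is at most $2^n$. So (\ref{eq:size}) and (\ref{eq:dom}) give $|\tor(\tM)|\leq c_n\|z\|$. Take the infimum over $z$.
\end{proof}

We shall construct small fundamental cycles by moving the vertices of a triangulation so that most simplices degenerate. Let $\mathcal K$ be any triangulation of $M$, and let $V$ be the vertex set of its lift $\widetilde{\mathcal K}$. A \emph{random vertex map} is a collection of maps $\phi_x:V\to\tM$ with $\phi_{\g x}(\g v)=\g\phi_x(v)$, such that each function $x\mapsto\phi_x(v)$ is measurable and takes countably many values. Put
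$$r(\phi)=\sum_\s\mu\{x:\ \phi_x\text{ is injective on the vertices of }\tilde\s\},$$
where $\s$ runs over the $n$-simplices of $\mathcal K$ and $\tilde\s$ is any lift of $\s$.

\begin{lemma}\label{lem:vertex}
For any action $\a$ and any random vertex map $\phi$, we have $\|M\|^\a\leq r(\phi)$.
\end{lemma}

\begin{proof}
Choose representatives of the finitely many orbits in $V$. For each of them, change $x\mapsto\phi_x(v)$ on a set of small measure so that it takes finitely many values, and extend equivariantly. This changes $r(\phi)$ by an arbitrarily small amount. So we may assume that each $\phi_x(v)$ takes finitely many values.

Choose a Borel linear order on $X$, and a linear order on a set $M_0$ of representatives of the $\G$-orbits in $\tM$. For $x\in X$, order the points $\g u$, where $u\in M_0$, by the lexicographic order of the pairs $(\g^{-1}x,u)$. Since the action is free, this is a linear order on $\tM$. It depends on $x$ measurably and equivariantly. Let $O_x:S_\ast\to S_\ast$ send each tuple with a repetition to zero, and each other tuple to its increasing rearrangement, multiplied by the sign of the permutation. This is a chain map.

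An ordering of the vertices of $\mathcal K$ defines an equivariant chain map $\iota:C_\ast(\widetilde{\mathcal K})\to S_\ast$. We may take $z_0=\iota[\tM]$, where $[\tM]$ is the sum of all oriented $n$-simplices of $\widetilde{\mathcal K}$. Put $u_x=O_x\phi_x\iota$ and $z_x=u_x[\tM]$. Then $z$ is a random cycle, and $\|z\|\leq r(\phi)$.

To see that $z$ is fundamental, we construct a homotopy by induction on the degree. For a representative $\s$ of each orbit of simplices, let $H_x(\s)$ be the cone, with a fixed vertex of $\s$ as its apex, over the reduced cycle
$$u_x(\s)-\iota(\s)-H_x(\d\s).$$
Extend $H$ equivariantly. Each $H_x(\s)$ takes finitely many values, and $u-\iota=\d H+H\d$. Hence $z-z_0$ is the boundary of the random chain $H[\tM]$.
\end{proof}

\noindent{\bf Definition 4.2.} A subset of $M$ is \emph{amenable} if, for each of its path components, the image of the fundamental group in $\G$ is amenable.

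Color the vertices of $\mathcal K$, and consider the graph formed by all the vertices and by the edges whose ends have the same color. We call the coloring \emph{amenable} if this graph is an amenable subset of $M$. An $n$-simplex is \emph{essential} if its $n+1$ vertices have distinct colors. \hfill$\diamondsuit$
\smallskip

Amenable localization bounds the simplicial volume by the number of essential simplices \cite{Gr2}, \cite{AK}. Here is its analogue for the $L^2$-torsion. As in \cite{S1} and \cite{LMS}, averaging over amenable groups is replaced by the Ornstein--Weiss theorem.

\begin{theorem}[{\bf Amenable Localization of the $L^2$-Torsion}]\label{th:loc}
Assume that a triangulation of $M$ has an amenable coloring with $r$ essential simplices. Then $\|M\|^\a\leq r$ for every action $\a$. If $\G$ is sofic and $M$ is $L^2$-acyclic, then
$$|\tor(\tM)|\leq c_n\,r.$$
If $\G$ is sofic and $r=0$, then $M$ is $L^2$-acyclic and $\tor(\tM)=0$.
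\end{theorem}

\begin{proof}
For each component of the graph from Definition 4.2, choose a component $G$ of its preimage in $\tM$. The stabilizer $\Lambda\subset\G$ of $G$ is amenable. Choose a finite set $U$ of representatives of the $\Lambda$-orbits of vertices of $G$, and a vertex $u_0\in U$.

Every vertex of $\widetilde{\mathcal K}$ can be written uniquely as $\g u$, with $u$ in one of the sets $U$. Every one-colored edge is a translate of an edge from a finite list. The edges in the list have the form $[u,\eta u']$, where $u,u'$ lie in the same set $U$ and $\eta$ lies in the corresponding group $\Lambda$.

Let $\e>0$. By \cite{OW}, the orbit relation of $\Lambda$ on $X$ is an increasing union of Borel equivalence relations with finite classes. Pick one of them such that, for each $\eta\in\Lambda$ in our list, the points $x$ and $\eta^{-1}x$ are equivalent outside a set of measure $\e$. Define $s(x)\in\Lambda$ by requiring $s(x)^{-1}x$ to be the least point in the class of $x$, for a fixed Borel order on $X$. If $x$ and $\eta^{-1}x$ are equivalent, then freeness of the action gives
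\begin{equation}\label{eq:selector}
\eta\,s(\eta^{-1}x)=s(x).
\end{equation}

For $u\in U$ and $\g\in\G$, put
$$\phi_x(\g u)=\g\,s(\g^{-1}x)\,u_0.$$
Doing this for all the components, we get a random vertex map. By (\ref{eq:selector}), the two ends of any one-colored edge have the same image outside a set of measure $\e$. Each inessential $n$-simplex contains such an edge. Therefore $r(\phi)\leq r+\e\,t$, where $t$ is the number of $n$-simplices of the triangulation.

Lemma \ref{lem:vertex} now gives $\|M\|^\a\leq r$. For the remaining assertions, apply Theorem \ref{th:PD} to a Bernoulli action.
\end{proof}

Let us restate this result for stratifications, which is the form that localization takes in \cite{K}. Suppose that $M$ is partitioned into connected locally closed submanifolds, the \emph{strata}. We assume that each stratum is a union of open simplices of $\mathcal K$, and that its frontier lies in strata of smaller dimensions.

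For a $0$-dimensional stratum $p$, let $\theta(p)$ be the number of flags of simplices
$$p=\s_0<\s_1<\dots<\s_n$$
such that the interior of each $\s_j$ lies in a $j$-dimensional stratum. Each such flag contains exactly one such flag of any subdivision of $\mathcal K$, and all the flags of the subdivision arise in this way. So $\theta(p)$ depends only on the $\mathsf{PL}$-type of the stratification near $p$.

\begin{corollary}\label{cor:strata}
Let $\G$ be sofic and $M$ be $L^2$-acyclic. For any stratification of $M$ by amenable strata,
$$|\tor(\tM)|\leq c_n\sum_p\theta(p),$$
where $p$ runs over the $0$-dimensional strata.
\end{corollary}

\begin{proof}
Color each vertex of the barycentric subdivision by the stratum that contains it. A one-colored edge lies in the corresponding stratum, so the coloring is amenable. An essential simplex is a flag $\s_0<\dots<\s_n$ whose interiors lie in distinct strata. The dimensions of these strata increase strictly, so they are $0,1,\dots,n$. Hence $r=\sum_p\theta(p)$.
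\end{proof}

For example, if the stratification near each $p$ looks like the dual cell decomposition of an $n$-simplex near its barycenter, then $\theta(p)=(n+1)!$.

\begin{corollary}\label{cor:cover}
Let $\G$ be sofic. If $M$ has a cover by amenable open sets such that no point lies in more than $n$ of them, then $M$ is $L^2$-acyclic and $\tor(\tM)=0$.
\end{corollary}

\begin{proof}
Subdivide the triangulation until the closed star of each vertex lies in a member of the cover, and use that member as the color of the vertex. A one-colored edge lies in the member of its color, so the coloring is amenable. An essential simplex would lie in $n+1$ distinct members. Therefore $r=0$.
\end{proof}

Now let $M$ be a Riemannian manifold. Its \emph{volume entropy} is
$$\operatorname{ent}(M)=\lim_{R\to\infty}R^{-1}\log\vol B(R),$$
where $B(R)$ is a ball of radius $R$ in $\tM$.

We use the following standard fact. There is a constant $\beta_n$ such that, for every closed Riemannian $n$-manifold $M$ and all sufficiently small $\ell>0$, some triangulation of $M$ has edges of length at most $\ell$ and has at most $\beta_n\ell^{-n}\vol(M)$ top-dimensional simplices. One may take the Delaunay triangulation of a suitably perturbed net \cite{BDG}. The metric is almost Euclidean at small scales, so a packing argument bounds the number of simplices.

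In the next proof, the strata are the cells of a random Voronoi decomposition of $\tM$. The weights are those of Gromov's smoothing technique \cite{Gr1}. Choosing a cell by competing exponential clocks is a known device from the theory of graph partitions \cite{BNS}.

\begin{theorem}[{\bf The Main Inequality for the $L^2$-Torsion}]\label{th:ent}
Let $M$ be a closed aspherical Riemannian $n$-manifold with a sofic fundamental group. If $M$ is $L^2$-acyclic, then
$$|\tor(\tM)|\leq2^n\beta_nc_n\cdot\operatorname{ent}(M)^n\vol(M).$$
If the infimum of $\operatorname{ent}(M)^n\vol(M)$ over all metrics on $M$ is zero, then $M$ is $L^2$-acyclic and $\tor(\tM)=0$.
\end{theorem}

\begin{proof}
Let $\a$ be the Bernoulli action on $X=(0,\infty)^\G$, where the coordinates $x_\g$ are independent exponential variables of rate $1$. Fix $o\in\tM$ and $a>\operatorname{ent}(M)$. For $v\in\tM$, put
$$w_\g(v)=e^{-a\,d(v,\g o)},\qquad W(v)=\sum_\g w_\g(v)<\infty,\qquad t_\g(v)=x_\g/w_\g(v).$$
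For a fixed $v$, the $t_\g(v)$ are independent exponential variables with rates $w_\g(v)$. Their minimum is almost surely attained at a unique $\g$, and it is exponential with rate $W(v)$. Put $\phi_x(v)=\g o$ for this $\g$. On the vertices of a triangulation, this defines a random vertex map.

Take a triangulation with edges of length at most $\ell$ and at most $\beta_n\ell^{-n}\vol(M)$ top simplices. Let $v_0,\dots,v_n$ be the vertices of a lifted simplex, and write $\phi_x(v_j)=\g_jo$. Then
$$t_{\g_j}(v_0)\leq e^{a\ell}\,t_{\g_j}(v_j)\leq e^{a\ell}\,t_{\g_0}(v_j)\leq e^{2a\ell}\,t_{\g_0}(v_0).$$
Put $t=t_{\g_0}(v_0)$ and $\kappa=e^{2a\ell}-1$. If the $\g_j$ are distinct, then at least $n$ of the variables $t_\g(v_0)$ with $\g\neq\g_0$ lie in the interval $[t,t+\kappa t]$.

Conditionally on $\g_0$ and $t$, the differences $t_\g(v_0)-t$ with $\g\neq\g_0$ are independent exponential variables with rates $w_\g(v_0)$. Each of them is at most $\kappa t$ with probability at most $w_\g(v_0)\kappa t$. Summing over the $n$-element subsets of $\G\setminus\{\g_0\}$, we bound the conditional probability of our event by
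$$\big(W(v_0)\,\kappa\,t\big)^n/n!.$$
The variable $W(v_0)t$ is exponential with rate $1$, so its $n$-th moment is $n!$. Hence $\phi_x$ is injective on the simplex with probability at most $\kappa^n$.

By Lemma \ref{lem:vertex},
$$\|M\|^\a\leq\beta_n\,\ell^{-n}\big(e^{2a\ell}-1\big)^n\vol(M).$$
Let $\ell\to0$, and then let $a\to\operatorname{ent}(M)$. The action $\a$ is sofic and does not depend on the metric, so Theorem \ref{th:PD} gives both assertions.
\end{proof}

Recall that the \emph{minimal volume} $\operatorname{minvol}(M)$ is the infimum of the volumes of the metrics whose sectional curvatures lie in $[-1,1]$.

\begin{corollary}\label{cor:vol}
There are constants $C(n)$ and $\e(n)>0$ with the following properties. Let $M$ be a closed aspherical Riemannian $n$-manifold with a sofic fundamental group and with $\operatorname{Ric}\geq-(n-1)$.
\begin{itemize}
\item If $M$ is $L^2$-acyclic, then $|\tor(\tM)|\leq C(n)\vol(M)$.
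\item If $\vol(M)<\e(n)$, then $M$ is $L^2$-acyclic and $\tor(\tM)=0$.
\end{itemize}
Consequently, both statements hold for any closed smooth aspherical $M$ with a sofic fundamental group, with $\operatorname{minvol}(M)$ in place of $\vol(M)$.
\end{corollary}

\begin{proof}
Bishop's inequality gives $\operatorname{ent}(M)\leq n-1$, so the first bullet follows from Theorem \ref{th:ent}. In the proof of his Isolation Theorem, Gromov shows that a closed $n$-manifold with $\operatorname{Ric}\geq-(n-1)$ and volume below a constant $\e(n)$ has an amenable open cover of multiplicity at most $n$ (\cite{Gr1}, Section 3.4; see also \cite{S1}). So the second bullet follows from Corollary \ref{cor:cover}.
\end{proof}

\noindent{\bf Example 4.1.} The $L^2$-torsion of a closed hyperbolic manifold of odd dimension $n\geq3$ is a nonzero universal multiple of its volume \cite{HS}. So the linear dependence on the volume in Theorem \ref{th:ent} and Corollary \ref{cor:vol} is optimal.

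Asphericity cannot be dropped. Let $N$ be a closed hyperbolic $3$-manifold, and put $M=N\times S^2$. By the product formula \cite{L2}, $M$ is $L^2$-acyclic and $\tor(\tM)=2\tor(\widetilde N)\neq0$. However, a cover of $N$ by contractible open sets of multiplicity $4$ pulls back to an amenable cover of the $5$-manifold $M$. Also, shrinking the sphere makes the volume arbitrarily small while preserving the entropy and the lower Ricci bound. \hfill$\diamondsuit$
\smallskip

Theorem \ref{th:dom} estimates each term of (\ref{eq:three}) separately. This gives further information about finite covers. Sauer \cite{S2} proved that their torsion homology grows subexponentially under the hypotheses below. The next theorem deals with the other two terms.

\begin{theorem}\label{th:approx}
Assume that $M$ has an amenable open cover of multiplicity at most $n$. Let $\G_1\supset\G_2\supset\cdots$ be normal subgroups of $\G$ of finite indices $N_i$, with trivial intersection. Give $M_i=\G_i\backslash\tM$ the lifted triangulation. Then, for every $k$, the following hold as ordinary limits:
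$$\lim_{i\to\infty}\frac{\log{\det}'\big(\d_k\,|\,C_\ast(M_i)\big)}{N_i}=\log\det\d_k,\qquad\lim_{i\to\infty}\frac{\log R_k(M_i)}{N_i}=0.$$
\end{theorem}

\begin{proof}
Let $\a$ be the action on $\varprojlim\G/\G_i$, with the sofic approximation $\G/\G_i$. The complexes $C^i$ are then the simplicial chain complexes of the $M_i$, and no basis vectors are discarded.

By Theorem \ref{th:loc} and the proof of Corollary \ref{cor:cover}, we have $\|M\|^\a=0$. By the proof of Theorem \ref{th:PD}, $C_\ast$ is dominated by complexes of arbitrarily small size with $m=n+1$. So $C_\ast$ is $L^2$-acyclic, and (\ref{eq:terms}) gives $\delta_k=r_k=0$. In view of (\ref{eq:defect}), both formulas hold along our ultrafilter. Since the ultrafilter was arbitrary, they hold as ordinary limits.
\end{proof}

\noindent{\bf Question 4.1.} Does Corollary \ref{cor:cover} remain true for non-sofic fundamental groups? In that generality, we do not even know whether the determinants that define $\tor(\tM)$ are nonzero. \hfill$\diamondsuit$

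\begin{thebibliography}{FLPS}

\bibitem[AK]{AK} Alpert, H., Katz, G., \emph{Using simplicial volume to count multi-tangent trajectories of traversing vector fields}, Geom. Dedicata 180 (2016).

\bibitem[BV]{BV} Bergeron, N., Venkatesh, A., \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

\bibitem[BDG]{BDG} Boissonnat, J.-D., Dyer, R., Ghosh, A., \emph{Delaunay triangulation of manifolds}, Found. Comput. Math. 18 (2018).

\bibitem[BNS]{BNS} Buchbinder, N., Naor, J., Schwartz, R., \emph{Simplex partitioning via exponential clocks and the multiway cut problem}, Proceedings of STOC 2013.

\bibitem[EL]{EL} Elek, G., Lippner, G., \emph{Sofic equivalence relations}, J. Funct. Anal. 258 (2010).

\bibitem[ES]{ES} Elek, G., Szab\'o, E., \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005).

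\bibitem[FLPS]{FLPS} Frigerio, R., L\"oh, C., Pagliantini, C., Sauer, R., \emph{Integral foliated simplicial volume of aspherical manifolds}, Israel J. Math. 216 (2016).

\bibitem[Gr1]{Gr1} Gromov, M., \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[Gr2]{Gr2} Gromov, M., \emph{Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles}, Geom. Funct. Anal. 19 (2009).

\bibitem[GS]{GS} Gromov, M., Shubin, M., \emph{Von Neumann spectra near zero}, Geom. Funct. Anal. 1 (1991).

\bibitem[HS]{HS} Hess, E., Schick, T., \emph{$L^2$-torsion of hyperbolic manifolds}, Manuscripta Math. 97 (1998).

\bibitem[Ka]{Ka} Kammeyer, H., \emph{A counterexample to the determinant approximation conjecture}, arXiv:2609.15567.

\bibitem[K]{K} Katz, G., \emph{Complexity of shadows and traversing flows in terms of the simplicial volume}, J. Topol. Anal. 8 (2016).

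\bibitem[LT]{LT} Li, H., Thom, A., \emph{Entropy, determinants, and $L^2$-torsion}, J. Amer. Math. Soc. 27 (2014).

\bibitem[LMS]{LMS} L\"oh, C., Moraschini, M., Sauer, R., \emph{Amenable covers and integral foliated simplicial volume}, New York J. Math. 28 (2022).

\bibitem[L1]{L1} L\"uck, W., \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem[L2]{L2} L\"uck, W., \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem[LS]{LS} L\"uck, W., Schick, T., \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999).

\bibitem[OW]{OW} Ornstein, D., Weiss, B., \emph{Ergodic theory of amenable group actions. I: The Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980).

\bibitem[P]{P} P\u aunescu, L., \emph{On sofic actions and equivalence relations}, J. Funct. Anal. 261 (2011).

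\bibitem[S1]{S1} Sauer, R., \emph{Amenable covers, volume and $L^2$-Betti numbers of aspherical manifolds}, J. Reine Angew. Math. 636 (2009).

\bibitem[S2]{S2} Sauer, R., \emph{Volume and homology growth of aspherical manifolds}, Geom. Topol. 20 (2016).

\bibitem[Sch]{Sch} Schmidt, M., \emph{$L^2$-Betti numbers of $\mathcal R$-spaces and the integral foliated simplicial volume}, Ph.D. thesis, M\"unster, 2005.

\bibitem[W]{W} Wegner, C., \emph{$L^2$-invariants of finite aspherical CW-complexes}, Manuscripta Math. 128 (2009).

\end{thebibliography}

\end{document}
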